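\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\pa{\partial}
\def\ls{\lesssim}
\def\ep{\varepsilon}
\def\bg{\bar g}
\def\hu{\hat u}
\def\M{\mathcal M}
\def\RR{\mathcal R}
\def\D{\mathcal D}
\def\la{\langle}
\def\ra{\rangle}
\def\id{\mathrm{id}}
\def\osc{\operatorname{osc}}

\title[Generic nonexistence in every wave gauge]{Generic nonexistence of low regularity solutions to Einstein's equations in every wave gauge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $3/2<s\le 2$. We prove that Baire generic asymptotically flat vacuum data in $H^s$ have no $H^s$ development in any wave coordinates or generalized wave coordinates, near any point and for any positive time. If $s<2$ they have none in $H^\sigma$ for any $\sigma>\max(3/2,2s-2)$. This strengthens the $H^2$ counterexample of Ettinger and Lindblad. The main step is a weak--strong uniqueness theorem for plane waves, valid for all $\sigma>3/2$ and proved with spinors.
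\end{abstract}
\maketitle

\section{Introduction}

If the coordinates $y=(y^0,\dots,y^3)$ satisfy
\begin{equation}\label{gauge}
g^{\mu\nu}\Gamma^\beta_{\mu\nu}=F^\beta(y,g),
\end{equation}
then the vacuum equations $\mathrm{Ric}(g)=0$ take the form
\begin{equation}\label{reduced}
\pa_\mu(g^{\mu\nu}\pa_\nu g)=\mathcal N(y,g,\pa g),\qquad |\mathcal N|\ls 1+|\pa g|^2 .
\end{equation}
Wave coordinates are the case $F=0$. Other choices of $F$ give generalized wave coordinates, for instance the wave map gauge.

Initial data are a Riemannian metric $\gamma$ and a symmetric tensor $k$ on $\R^3$ satisfying the constraints
\begin{equation}\label{constraints}
R(\gamma)-|k|^2+(\operatorname{tr}k)^2=0,\qquad \operatorname{div}k-d\operatorname{tr}k=0 .
\end{equation}
Let $e$ be the Euclidean metric and $s>3/2$. We denote by $\mathcal C^s$ the set of all such data, small or large, with
\[
(\gamma-e,k)\in\mathcal X=(\dot H^1\cap\dot H^s)\times H^{s-1}.
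\]
It is a closed subset of an open subset of a Banach space, hence a Baire space. We ask whether these data can be evolved, even locally, in some coordinates of the type \eqref{gauge}.

\begin{defin}\label{def:dev}
Let $\sigma>3/2$. An \emph{$H^\sigma$ development} of $(\gamma,k)$ over an open set $\Omega\subset\R^3$ is a pair $(g,\iota)$ with the following properties.
\begin{enumerate}
\item $g$ is a continuous Lorentzian metric on $[0,T]\times\overline{\Omega'}$, for some $T>0$ and some ball $\Omega'$. The slices $y^0=\mathrm{const}$ are spacelike, and
\[
g\in L^\infty([0,T];H^\sigma(\Omega')),\qquad \pa_0g\in L^\infty([0,T];H^{\sigma-1}(\Omega')).
\]
\item $\mathrm{Ric}(g)=0$ in distributions, and \eqref{gauge} holds for some $F\in C^{1,1}$.
\item $\iota:\Omega\to\Omega'$ is a local diffeomorphism of class $C^1\cap H^2_{\rm loc}$ which pulls the first and second fundamental forms of $\{y^0=0\}$ back to $\gamma$ and $k$.
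\end{enumerate}
\end{defin}

Thus the function $F$, the initial lapse and shift, and the initial spatial coordinates are all free. No Strichartz bound is assumed, and $g$ need not be a limit of smooth solutions.

Local existence in wave coordinates goes back to Choquet-Bruhat \cite{CB}, and it holds for $s>2$ by Klainerman--Rodnianski \cite{KR} and Smith--Tataru \cite{ST}. At $s=2$, Klainerman--Rodnianski--Szeftel \cite{KRS} control the evolution of maximal data, but in another gauge. Following Lindblad's counterexamples for model equations \cite{L1,L2}, Ettinger and Lindblad \cite{EL} found a vacuum solution in wave coordinates, on a domain of dependence, which is small in $H^2$ initially and has infinite $H^2$ norm at all later times. Their theorem concerns one solution in one system of wave coordinates. To exclude all solutions one needs a uniqueness theorem, and the standard ones do not apply in $H^2$. We prove the following.

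\begin{theorem}\label{main}
Let $3/2<s\le2$. There is a dense $G_\delta$ set $\mathcal P\subset\mathcal C^s$ such that no element of $\mathcal P$ has an $H^s$ development over any nonempty open set. If $s<2$, no element of $\mathcal P$ has an $H^\sigma$ development over any nonempty open set for any
\[
\sigma>\max(3/2,\,2s-2).
\]
\end{theorem}

\begin{rema}
By \cite{KR,ST} the bound $s\le2$ is optimal, and $s=3/2$ is the scaling exponent. The set $\mathcal P$ contains data arbitrarily close to those of Minkowski space. For $s\le7/4$ its elements have no development at any regularity above scaling. We do not know whether the exponent $2s-2$ is optimal. The theorem also does not decide whether the equations are ill-posed for $s<2$ in \emph{all} gauges; see \cite[Problem 2.1]{LM}.
\end{rema}

The mechanism is the one found in \cite{EL}, and we first describe it heuristically. With $u=x_1-t$, $v=x_1+t$ and $x'=(x_2,x_3)$, consider a plane wave
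\begin{equation}\label{rosen}
\bg=du\,dv+a(u)^2dx_2^2+b(u)^2dx_3^2,\qquad a=\rho e^{\chi},\quad b=\rho e^{-\chi}.
\end{equation}
It is vacuum when $\rho''=-(\chi')^2\rho$. The functions $u,x_2,x_3$ solve the wave equation, but $\Box_{\bg}v=-4\vartheta$, where $\vartheta=-\rho'/\rho\approx\int(\chi')^2du$. If $v$ is replaced by a wave coordinate, the metric inherits the regularity of $\vartheta$. On the tube $u\sim h$, $|x'|\ls\sqrt h$, a profile with $\chi'\sim h^{s-2}$ has unit size in $H^s$, while $\vartheta\sim h^{2s-3}$ has unit size only in $H^{2s-2}$. At $s=2$ the loss is logarithmic.

The proof has three parts. First we show that every development of plane wave data is isometric to the plane wave in the domain of dependence. The energy method is not available, since $\pa g$ need not lie in $L^1L^\infty$. We use instead the parallel spinor of the plane wave and Witten's identity \cite{W,PT}. Rigidity theorems for smooth pp-waves based on this identity are due to Hirsch--Zhang \cite{HZ} and Gl\"ockle \cite{G}, who also treats compactly supported changes of the data. Witten's argument for $C^0\cap W^{1,n}$ Riemannian metrics is due to Lee--LeFloch \cite{LL}. Second, we show that the loss occurs for every choice of the coordinates. Third, we insert a small piece of plane wave into arbitrary data, using the conic solution operators of Mao--Tao \cite{MT} (see also \cite{MOT}), and apply Baire's theorem. For pathological sets of data for semilinear equations, compare \cite{SuT,CG}.

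\section{The plane waves and the reduction to three lemmas}

We call $\sigma$ \emph{admissible} if $\sigma=s=2$, or if $s<2$ and $\max(3/2,2s-2)<\sigma\le s$. It suffices to consider admissible $\sigma$. Put
\[
q=\frac6{5-2\sigma}\in(3,6],\qquad \alpha=1-\frac3q=\sigma-\frac32,
\]
so that $H^{\sigma-1}(\R^3)\subset L^q$. The Minkowski metric is $m=du\,dv+dx_2^2+dx_3^2$, and the indices $A,B$ take the values $2,3$.

\subsection{Rough metrics}
On an open subset $U$ of $\R^4$ we use the Morrey norm
\[
\|\phi\|_\M^q=\sup_{B_r}\frac1r\int_{U\cap B_r}|\phi|^q,
\]
the supremum being over all balls. The space $\M$ contains $L^\infty_tL^q_x$ and is invariant under bi-Lipschitz maps. Moreover
\begin{equation}\label{morrey}
\|r\phi(r\,\cdot)\|_\M\le r^\alpha\|\phi\|_\M,\qquad \int_{U\cap B_r}|\phi|\ls r^{3+\alpha}\|\phi\|_\M .
\end{equation}
We use Morrey's lemma in the following form: if $U$ is bounded and convex and $\int_{U\cap B_r}|\pa\phi|\le Kr^{3+\alpha}$ for all balls, then the $C^\alpha$ seminorm of $\phi$ is at most $C_UK$ \cite[Chapter 7]{GT}. A function is of class $\RR$ if it is continuous and its first derivatives are locally in $\M$. A map is of class $\RR^1$ if its first derivatives are of class $\RR$.

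Let $\mathcal T=H^1\cap L^6(\R^4)$. Locally, multiplication by a function in $C^0\cap W^{1,3}$ is bounded on $\mathcal T$, and hence on its dual $\mathcal T'$. The curvature $\pa\Gamma+\Gamma\Gamma$ of a $C^0\cap W^{1,3}$ metric lies locally in $\mathcal T'$ and depends continuously on the metric. By approximation, the symmetries of the curvature, the structure equations in frames of class $\RR$, and the transformation law under diffeomorphisms of class $\RR^1$ therefore hold for metrics of class $\RR$.

By an \emph{isometry} from $\bg$ to $g$ we mean a map $\Psi$ of class $\RR^1$ with $\Psi^*g=\bg$. It satisfies, almost everywhere,
\begin{equation}\label{hess}
\pa_\mu\pa_\nu\Psi=\bar\Gamma^\beta_{\mu\nu}\pa_\beta\Psi-\Gamma(\Psi)(\pa_\mu\Psi,\pa_\nu\Psi).
\end{equation}
If $\bg$ is smooth, an isometry on a connected domain is determined by its $1$-jet at one point. Indeed, given two of them with the same $1$-jet, $\Psi_2^{-1}\circ\Psi_1$ is a local isometry of $\bg$, and for it \eqref{hess} is an ODE with smooth coefficients along each line. This also applies to half neighborhoods in $\{t\ge0\}$. The three dimensional version of \eqref{hess} shows that the map $\iota$ in Definition \ref{def:dev} is in $W^{2,q}_{\rm loc}$.

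A development is of class $\RR$, and it has some more regularity in time. The right side of \eqref{reduced} is in $L^\infty L^{q/2}\subset L^\infty H^{\sigma-2}$, and multiplication by $H^\sigma$ preserves $H^{\sigma-1}$ and $H^{\sigma-2}$. Hence
\begin{equation}\label{timereg}
\pa_0^2g\in L^\infty H^{\sigma-2},\qquad \pa g\in C([0,T];L^3)\cap H^{\sigma-1}((0,T)\times\Omega'),
\end{equation}
where the second statement follows from the first by interpolation. In particular the second fundamental form of $\{y^0=0\}$ is defined.

\subsection{The plane waves}
For $0<u<1/2$ let $\ell=\log(1/u)$. Given a small $\delta>0$, define $\bg$ by \eqref{rosen} with $\chi(0)=0$ and
\[
\chi'=\Lambda=\begin{cases}\delta\,u^{s-2}\ell^{-2},& s<2,\\ \delta\,\ell^{1/3},& s=2,\end{cases}
\qquad \rho''=-\Lambda^2\rho,\quad\rho(0)=1,\quad\rho'(0)=0 .
\]
The profile for $s=2$ is that of \cite{EL}. Since $\Lambda^2$ is integrable, $\rho$ is close to $1$. The metric is smooth for $u>0$, and it is vacuum because $a''/a+b''/b=0$. Note that $\Lambda\to\infty$ and $\Lambda=o(u^{-1/2})$ as $u\to0$.

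Put $\lambda=1$ if $s<2$ and $\lambda=1/\ell$ if $s=2$. Direct differentiation gives $|u\Lambda'|+|u^2\Lambda''|\ls\lambda\Lambda$ and $u^2(\Lambda^2)''\sim\lambda\Lambda^2$ for small $u$. Here $\sim$ means that the ratio lies between two positive constants. The function $\vartheta=-\rho'/\rho$ satisfies $\vartheta'=\Lambda^2+\vartheta^2$, and $u\Lambda$ tends to zero like a power of $u$. So for small $u$
\begin{equation}\label{asym}
\begin{gathered}
0\le\vartheta\ls u\Lambda^2,\qquad u^2\vartheta'''\sim\lambda\Lambda^2,\\
|a^{-2}-1|\ls u\Lambda,\qquad u^2|(a^{-2})'''|\ls\lambda\Lambda,
\end{gathered}
\end{equation}
and the same bounds hold with $b$ in place of $a$.

The data of $\bg$ on $t=0$ are
\begin{equation}\label{pwdata}
\bar\gamma=dx_1^2+a(x_1)^2dx_2^2+b(x_1)^2dx_3^2,\qquad \bar k=-\tfrac12\pa_1\bar\gamma .
\end{equation}
As in \cite{EL}, we use a cone which is wider than the light cone in the directions $x'$. Let
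\[
f=(1-t)^2-(x_1-1)^2-\tfrac12|x'|^2=u(2-v)-\tfrac12|x'|^2,
\]
and $D=\{0\le t<1,\ f>0\}$, $E=D\cap\{t=0\}$. The ellipsoid $E$ is tangent to the plane $x_1=0$ at the origin, and $u>0$ in $D$.

Theorem \ref{main} rests on three lemmas.

\begin{lemma}\label{lem:unique}
Suppose that $(\gamma,k)$ equals \eqref{pwdata} on $r_0E$ for some $r_0>0$, and let $(g,\iota)$ be an $H^\sigma$ development over a neighborhood of the origin. After an affine change of the coordinates $y$, there are $r>0$ and an isometry $\Psi$ from $(rD,\bg)$ to $g$ such that
\[
\Psi|_{t=0}=\iota,\qquad |d\Psi-I|\le 1/10,\qquad d\Psi\in C^\alpha(\overline{rD}).
\]
\end{lemma}

\begin{lemma}\label{lem:loss}
If $\sigma$ is admissible, there is no isometry as in Lemma \ref{lem:unique}.
\end{lemma}

\begin{lemma}\label{lem:dense}
Let $\Omega\subset\R^3$ be a ball. Consider the data in $\mathcal C^s$ which, in some affine coordinates with origin in $\Omega$, equal \eqref{pwdata} on $r_0E$ for some $r_0,\delta>0$. These data are dense in $\mathcal C^s$.
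\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a rational admissible $\sigma$, balls $\Omega,\Omega'$ with rational centers and radii, and an integer $M$. Let $\mathcal E\subset\mathcal C^s$ consist of the data which have an $H^\sigma$ development over $\Omega$ on $[0,1/M]\times\Omega'$ with $(g_{ij})\ge1/M$ and
\[
\|g\|_{L^\infty H^\sigma}+\|\pa_0g\|_{L^\infty H^{\sigma-1}}+\|g^{-1}\|_{L^\infty}+\|F\|_{C^{1,1}}+\|\iota\|_{W^{2,q}(\Omega)}\le M .
\]
Any data with a development excluded by the theorem belong to one of these countably many sets. By the three lemmas, $\mathcal E$ has empty interior.

It remains to see that $\mathcal E$ is closed. Let $(\gamma_n,k_n)\in\mathcal E$ converge to $(\gamma,k)$, with developments $(g_n,\iota_n)$ and gauge functions $F_n$. The bounds \eqref{timereg} are uniform in $n$. Along a subsequence, therefore, $g_n\to g$ uniformly, $\pa g_n\to\pa g$ in $C([0,1/M];L^3)$, and $\iota_n\to\iota$, $F_n\to F$ locally in $C^1$. The limits obey the same bounds, and $g$ is vacuum and satisfies \eqref{gauge}. The map $\iota$ is isometric, so it is a local diffeomorphism into $\Omega'$. The $\iota_n$ are locally uniformly bi-Lipschitz, so the pullbacks of the second fundamental forms converge in $L^2_{\rm loc}$. Hence $(\gamma,k)\in\mathcal E$. We take $\mathcal P$ to be the complement of the union of the sets $\mathcal E$.
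\end{proof}

\section{Local rigidity of plane waves}

In this section we write plane waves in Brinkmann form,
\begin{equation}\label{brink}
\bg=m+H(u,x')\,du^2,
\end{equation}
where $H$ is a harmonic polynomial in $x'$ of degree at most two, with coefficients smooth in $u$. The metric \eqref{rosen} takes this form in the coordinates $u$, $v-aa'x_2^2-bb'x_3^2$, $ax_2$, $bx_3$, with $H=(a''/a)x_2^2+(b''/b)x_3^2$ in the new variables.

Fix a smooth function $0\le\varphi(x)\le1$ which vanishes for $|x|\le1$ and equals $1$ for $|x|\ge2$. Let $\kappa$ be a small absolute constant, chosen below, and put
\[
\tau=t+10\kappa\varphi(x),\qquad U=\{|\tau|<2\kappa,\ |x|<3\}.
\]
In the coordinates $(\tau,x)$ the set $U$ is convex.

\begin{prop}\label{prop:rigid}
The following holds for all sufficiently small $\ep$. Suppose that the coefficients of $H$ are at most $\ep$ in $C^2([-10,10])$. Let $g$ be a vacuum metric of class $\RR$ on $\{|t|<1,\ |x|<3\}$ such that
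\[
\|g-m\|_{L^\infty}+\|\pa g\|_\M\le\ep,\qquad g=\bg\quad\text{for }t<-\kappa .
\]
Then there is a map $\Phi$ of class $\RR^1$ on $U$ with $\Phi^*\bg=g$, which is the identity for $t<-\kappa$ and satisfies $\|\Phi-\id\|_{C^1}\ls\ep$.
\end{prop}

\begin{proof}
For an arbitrary function $H(u,x')$, the coframe $\theta^u=du$, $\theta^v=dv+H\,du$, $\theta^A=dx_A$ of \eqref{brink} satisfies
\begin{equation}\label{structure}
\nabla\theta^u=0,\qquad \nabla\theta^A=\omega^A\otimes\theta^u,\qquad \nabla\theta^v=-2\,\omega^A\otimes\theta^A,
\end{equation}
with $\omega^A=\frac12\pa_AH\,du$. This says that the connection takes values in the Lie algebra of null rotations fixing $\theta^u$. These rotations form the stabilizer in $SL(2,\mathbb C)$ of a nonzero Weyl spinor $\psi_0$. So the spinor field with constant components $\psi_0$ is parallel.

For any metric $g$ close to $m$ we trivialize the spinor bundle by the orthonormal frame $(m^{-1}g)^{-1/2}\pa_\mu$. For \eqref{brink} this gives the coframe above. The spin connection is then $\nabla=\pa+\mathcal A$ with $|\mathcal A|\ls|\pa g|$.

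\smallskip
\emph{Step 1: a parallel spinor on almost every slice.}
Let $\nu\in\{0,\kappa\}$ and $\Sigma_c=\{\tau=c+\nu x_3\}$ for $|c|<5\kappa$. We parametrize $\Sigma_c$ by $x\in\R^3$. Multiply $H$ by a cutoff which equals $1$ for $|u|+|x'|\le8$ and $0$ for $|u|+|x'|\ge10$. On the union of the $\Sigma_c$ we use the metric $g$ for $|x|<3$, and the metric \eqref{brink} with the truncated $H$ for $|x|>2$. They agree on the overlap, where $t<-2\kappa$. For $|x|>2$ the field $\psi_0$ is parallel and $|\mathcal A|\ls\ep$, and $\mathcal A=0$ on $\Sigma_c$ for $|x|>20$.

Let $\D=\sum e_i\cdot\nabla_{e_i}$, where $e_i$ is an orthonormal basis of $T\Sigma_c$. We use the positive Hermitian product on spinors defined by the unit normal $n$. For smooth metrics Witten's identity \cite{W,PT} states that
\begin{equation}\label{witten}
Q(\psi_1,\psi_2):=\int_{\Sigma_c}\la\D\psi_1,\D\psi_2\ra-\la\nabla\psi_1,\nabla\psi_2\ra=\int_{\Sigma_c}\la\mathcal G\psi_1,\psi_2\ra
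\end{equation}
for smooth $\psi_1$ and $\psi_2\in C_0^\infty$. Here $\nabla$ is taken along $\Sigma_c$, and $\mathcal G$ is a Hermitian endomorphism depending linearly on the Einstein tensor.

Apply this to smooth approximations of our metric, with $\psi_1,\psi_2$ depending only on $x$, and integrate against a test function of $c$. The left side converges because it is quadratic in $\pa g$. The right side is the pairing of the Einstein tensor with a test function converging in $\mathcal T$, so it converges too. Letting $\psi_1,\psi_2$ range over a countable dense set, we find that for almost every $c$ we have $\mathcal A\in L^q(\Sigma_c)$ and \eqref{witten} holds for all $\psi_1\in\mathbb C\psi_0+\dot H^1$ and $\psi_2\in\dot H^1$. The endomorphism $\mathcal G$ is smooth, of size $O(\ep)$ and supported in $3\le|x|\le20$. Also $\mathcal G\psi_0=0$, because $\psi_0$ is parallel there. Fix such a $c$.

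We have $Q(\psi_0,\phi)=0$ for $\phi\in\dot H^1$. Taking for $\phi$ a cutoff of $\psi_0$ gives $Q(\psi_0,\psi_0)=0$, since $\nabla\psi_0$ has compact support. Suppose now that $\phi\in\dot H^1$, that $\psi$ is either $\phi$ or $\psi_0+\phi$, and that $\D\psi=0$. Then
\[
\|\nabla\psi\|_{L^2}^2=-Q(\psi,\psi)=-Q(\phi,\phi)\ls\ep\int_{|x|>2}\frac{|\phi|^2}{|x|^2}.
\]
For $|x|>2$ we have $\pa\phi=\nabla\psi-\mathcal A\phi$. Hardy's inequality on this exterior region gives
\[
\int_{|x|>2}\frac{|\phi|^2}{|x|^2}\ls\int_{|x|>2}|\pa\phi|^2\ls\|\nabla\psi\|_{L^2}^2+\ep^2\int_{|x|>2}\frac{|\phi|^2}{|x|^2}.
\]
Hence $\nabla\psi=0$, and $\phi=0$ for $|x|>2$.

If $\psi=\phi$, then $\phi$ solves a linear ODE with integrable coefficients on almost every line parallel to the $x_1$ axis, so $\phi=0$. Thus $\D:\dot H^1\to L^2$ is injective. It is the sum of the flat Dirac operator, which is an isomorphism, an operator of norm $O(\kappa+\ep)$, and multiplication by a compactly supported $L^q$ matrix, which is compact. We fix $\kappa$ so small that $\D$ has index zero. Then $\D\phi=-\D\psi_0$ has a solution, and $\psi_c=\psi_0+\phi$ is parallel along $\Sigma_c$ and equals $\psi_0$ for $|x|>2$. From now on constants may depend on $\kappa$.

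\smallskip
\emph{Step 2: a parallel spinor on $U$.}
We work in the coordinates $(\tau,x)$. Define $\psi$ on almost every line parallel to the $x_1$ axis by parallel transport of $\psi_0$ from the left end of the line in $U$. Then $\psi$ is a measurable Weyl spinor, and $|\log(|\psi|/|\psi_0|)|\ls\int|\mathcal A|\,dx_1$ belongs to $L^q(U)$.

Both families of slices cover $U$, and both consist of unions of such lines. So in each family $\psi=\psi_c$ almost everywhere on $\Sigma_c\cap U$, for almost every $c$. Consequently $\psi$ is parallel along almost every line in each of the four independent directions $\pa_1$, $\pa_2$, $\pa_3$, $\pa_3+\kappa\pa_\tau$. It follows that $|\pa\log|\psi||\ls|\mathcal A|$ in distributions, and $\psi$ is bounded by Morrey's lemma. Therefore $\nabla\psi=0$ in $U$ and
\[
\|\pa\psi\|_\M+\|\psi-\psi_0\|_{L^\infty}\ls\ep .
\]

Rotate the frame by an element of $SL(2,\mathbb C)$ which depends smoothly on $\psi$, takes $\psi_0$ to $\psi$, and is the identity when $\psi=\psi_0$. In the new frame the connection annihilates $\psi_0$. We obtain a coframe of class $\RR$ such that
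\[
g=\theta^u\theta^v+(\theta^2)^2+(\theta^3)^2
\]
and \eqref{structure} holds with $\|\omega^A\|_\M\ls\ep$. It is $O(\ep)$ close to $(du,dv,dx_A)$, and it is the coframe of $\bg$ for $|x|>2$. Since $\theta^u$ is closed, $\theta^u=d\hu$ with $\hu=u$ for $|x|>2$.

\smallskip
\emph{Step 3: the curvature.}
Write $\frac12\pa_AH=S_{AB}(u)x_B+c_A(u)$, so that $S$ is symmetric and trace free. We claim that
\begin{equation}\label{curv}
d\omega^A=S_{AB}(\hu)\,\theta^B\wedge d\hu .
\end{equation}
This holds for $|x|>2$. By \eqref{structure} the Riemann tensor is, up to sign, $\sum_A d\omega^A\otimes(\theta^A\wedge\theta^u)$. Its pair symmetry gives $d\omega^A=\hat S_{AB}\theta^B\wedge d\hu$ with $\hat S$ symmetric and locally in $\mathcal T'$. The equation $\mathrm{Ric}=0$ says that $\hat S$ is trace free. Put
\[
\theta=\theta^2+i\theta^3,\qquad W=(\hat S-S(\hu))_{22}-i(\hat S-S(\hu))_{23}.
\]
Then
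\[
W\theta\wedge d\hu=d(\omega^2-i\omega^3)-(S_{22}-iS_{23})(\hu)\,\theta\wedge d\hu .
\]
This form is closed, because $\theta\wedge d\hu$ is parallel, and it vanishes for $|x|>2$.

Use $\tau$, $\hu$ and $\zeta=x_2+ix_3$ as coordinates on $U$; this change is of class $\RR^1$. Modulo $d\tau$ and $d\hu$ we have $\theta=P(d\zeta+\mu\,d\bar\zeta)$, where $P$ and $\mu$ are of class $\RR$ and $|P-1|+|\mu|\ls\ep$. Closedness implies that $W_1=PW$ satisfies
\[
\pa_{\bar\zeta}W_1=\pa_\zeta(\mu W_1).
\]
After multiplication by a cutoff in $\tau$, we may assume that $W_1$ has compact support. We may then cut off $\mu$ as well.

Let $\mathcal B=\pa_\zeta\pa_{\bar\zeta}^{-1}$ be the Beurling transform in $\zeta$, which is bounded on $H^1(\R^4)$ and on $L^6(\R^4)$. Testing the equation with $\pa_{\bar\zeta}^{-1}\phi$ gives $\la W_1,\phi-\mu\mathcal B\phi\ra=0$ for $\phi\in C_0^\infty$, and hence for $\phi\in\mathcal T$. Now
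\[
\|\mu\mathcal B\phi\|_{H^1}\ls\ep\|\phi\|_{H^1}+\|\pa\mu\|_{L^3}\|\phi\|_{L^6},\qquad \|\mu\mathcal B\phi\|_{L^6}\ls\ep\|\phi\|_{L^6}.
\]
So $\mu\mathcal B$ is a contraction for the norm $\|\phi\|_{H^1}+K\|\phi\|_{L^6}$ if $K$ is large. Thus $I-\mu\mathcal B$ is onto $\mathcal T$, and $W_1=0$. This proves \eqref{curv}.

\smallskip
\emph{Step 4: the coordinates.}
We solve the system
\begin{equation}\label{system}
dX^A=\theta^A+p^Ad\hu,\qquad dp^A=-\omega^A+\tfrac12\pa_AH(\hu,X)\,d\hu .
\end{equation}
For $Z=(X,p)$ it reads $dZ=L(\hu)Z\,d\hu+\Xi$, where
\[
L=\begin{pmatrix}0&I\\S&0\end{pmatrix},\qquad \Xi=(\theta^A,\ c_A(\hu)d\hu-\omega^A).
\]
By \eqref{structure} and \eqref{curv}, $d\Xi=L\,d\hu\wedge\Xi$. If $\Pi'=L\Pi$ and $\Pi(0)=I$, then $\Pi(\hu)^{-1}\Xi$ is therefore a closed form with coefficients in $\M$. It has a primitive $Z_0$ of class $\RR$, and $Z=\Pi(\hu)Z_0$ solves \eqref{system}. We choose the constant of integration so that $Z=(x',0)$ for $|x|>2$. Then $X$ is of class $\RR^1$, and $|p|\ls\ep$ by Morrey's lemma.

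Let $\eta=\theta^v-2p^A\theta^A-|p|^2d\hu$, so that $g=d\hu\,\eta+|dX|^2$. By \eqref{structure} and \eqref{system},
\[
d\eta=-2(\omega^A+dp^A)\wedge(\theta^A+p^Ad\hu)=\pa_AH(\hu,X)\,dX^A\wedge d\hu .
\]
Hence $\eta=dV+H(\hu,X)\,d\hu$ for a function $V$ of class $\RR^1$, equal to $v$ for $|x|>2$. The map $\Phi=(\hu,V,X)$ satisfies $\Phi^*\bg=g$ and is $O(\ep)$ close to the identity in $C^1$. On the connected set $U\cap\{t<-\kappa\}$ it is an isometry of $\bg$ which is the identity for $|x|>2$. So it is the identity on all of that set.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $\bg$ be a smooth vacuum plane wave near a point $z$, and let $\phi$ be a smooth function with $\phi(z)=0$ and $d\phi(z)$ timelike. Let $\Psi$ be an isometry, defined on $\{\phi>0\}$ near $z$, from $\bg$ to a vacuum metric $g$ of class $\RR$. Assume that $\Psi$ is $C^1$ up to the boundary, that $\pa^2\Psi\in\M$, and that $\Psi(z)$ is an interior point of the domain of $g$. Then $\Psi$ extends to an isometry near $z$.
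\end{lemma}

\begin{proof}
Translate \eqref{rosen} in $v$ and $x'$ and pass to Brinkmann coordinates centered at $z$, so that $H(0)=0$. The Lorentz transformations fixing the direction of $du$ preserve the form \eqref{brink} and act transitively on timelike directions. So we may assume that $d\phi(0)$ is a positive multiple of $-dt$. By an affine change of coordinates in the target, $\Psi(0)=0$ and $d\Psi(0)=I$.

Replace $\bg$, $g$, $\Psi$ by $\bg(r\,\cdot)$, $g(r\,\cdot)$, $r^{-1}\Psi(r\,\cdot)$. For small $r$ the map $\Psi$ is defined on $\{-1<t<-\kappa/4,\ |x|<3\}$. As $r\to0$ it tends to the identity in $C^1$ there, and $\|\pa^2\Psi\|_\M+\|\pa g\|_\M\to0$ by \eqref{morrey}. Let
\[
\Psi_1=\id+\eta(t)(\Psi-\id),
\]
where $\eta=1$ for $t\le-\kappa$ and $\eta=0$ for $t\ge-\kappa/2$. For small $r$, Proposition \ref{prop:rigid} applies to $\Psi_1^*g$. The map $\Psi_1\circ\Phi^{-1}$ is an isometry from $\bg$ to $g$ on $\{|t|<3\kappa/2,\ |x|<1/2\}$. It equals $\Psi$ for $t<-\kappa$, and hence on the whole connected part of this set where $\phi>0$.
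\end{proof}

\section{Uniqueness inside the cone}

Here we prove Lemma \ref{lem:unique}. By an affine change of $y$ which preserves the foliation, we arrange that $\iota(0)=0$, $d\iota(0)=I$ and $g(0)=m$. We then rescale both metrics by a small factor $r$, as in the last proof. Given $\ep>0$, we may thus assume that $g$ is defined on $\{y^0\ge0,\ |y|<10\}$, that $\iota$ carries the data of $\bg$ on $E$ to those of $g$, and that
\begin{equation}\label{small}
\begin{gathered}
\|g-m\|_{L^\infty}+\|\pa g\|_\M+\|\iota-\id\|_{C^1(E)}\le\ep,\\
|\bg-m|\le\ep,\qquad|\bar\Gamma|\le\ep u^{-1/2}\quad\text{in }D .
\end{gathered}
\end{equation}
We say that an isometry $\Psi$ \emph{has the right data} if on $t=0$ it equals $\iota$ and maps $\pa_t$ to the future unit normal $n$ of $\{y^0=0\}$.

\begin{lemma}\label{lem:start}
Every point of $E$ has a neighborhood in $\{t\ge0\}$ on which there is an isometry with the right data.
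\end{lemma}

\begin{proof}
We attach the plane wave to the past of $g$. Write $y=(y^0,\vec y)$, let $j\in W^{2,q}$ be a local inverse of $\iota$, and decompose $\pa_0=Nn+\xi$ on $y^0=0$ with $\xi$ tangential. The vector $X=N\pa_t+dj(\xi)$ is in $W^{1,q}$. Take $\varrho\in C_0^\infty(\R^3)$ of integral one, and for small $y^0\le0$ put
\[
\Theta(y)=(0,j(\vec y))+y^0\int X(\vec y+y^0z)\varrho(z)\,dz .
\]
The first derivatives of the last term have the form $\int X(\vec y+y^0z)\varrho_\mu(z)\,dz$, with $\int\varrho_0=1$ and $\int\varrho_i=0$. So $\Theta$ is $C^1$ up to $y^0=0$, where $\pa_0\Theta=X$, and $\pa^2\Theta$ is continuous in $y^0$ with values in $L^q$.

Extend $g$ to $y^0<0$ by $\Theta^*\bg$. The extension is continuous, hence of class $\RR$, and $\pa g$ has traces in $L^3$ on $y^0=0$ from both sides. The two second fundamental forms agree, so $\pa_0g_{ij}$ has no jump for $i,j\ge1$. These are the only components of $g$ which are differentiated twice with respect to $y^0$ in the Riemann tensor. The curvature therefore has no part supported on $y^0=0$, and the extension is vacuum. Now apply Lemma \ref{lem:cont} to $\Theta^{-1}$ with $\phi=-t$.
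\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:unique}]
For $0\le c<1$ the set $D_c=D\cap\{f>c\}$ is convex. The differential $df$ is timelike in $D$, since
\[
\bg^{-1}(df,df)=-4u(2-v)+a^{-2}x_2^2+b^{-2}x_3^2\le-4f<0 .
\]
Consider those $c$ for which there is an isometry $\Psi$ on $D_c$ with the right data and with $|d\Psi-I|\le1/10$. By Lemma \ref{lem:start} this includes all $c$ close to $1$. The isometries for different $c$ agree, so there is one on $D_{c_*}$, where $c_*$ is the infimum of these $c$.

This map is bi-Lipschitz. By \eqref{hess}, \eqref{small} and \eqref{morrey}, and since $\alpha\le1/2$,
\begin{equation}\label{apriori}
\int_{D_{c_*}\cap B_R}|\pa^2\Psi|\ls\ep R^{3+\alpha}
\end{equation}
for all balls $B_R$. By Morrey's lemma $d\Psi\in C^\alpha(\overline{D_{c_*}})$. If $z=(t,x)\in D_{c_*}$, the segments from $z$ to the points $(0,x+tw)$, $|w|\le1$, lie in $D_{c_*}$. Integrating along them, averaging in $w$ and using \eqref{apriori} on dyadic shells, we get
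\begin{equation}\label{improved}
|d\Psi(z)-I|\ls\ep+\int_{D_{c_*}}\frac{|\pa^2\Psi(z')|}{|z-z'|^3}\,dz'\ls\ep,
\end{equation}
with a constant independent of $c_*$.

Suppose that $c_*>0$. Then $u\ge c_*/2$ on $D_{c_*}$, so $\bar\Gamma$ is bounded there and $\pa^2\Psi\in\M$. Let $z$ be a boundary point with $f(z)=c_*$. If $t(z)>0$, then $\Psi^0(z)\ge t(z)/2>0$, and Lemma \ref{lem:cont} extends $\Psi$ to a ball centered at $z$. If $t(z)=0$, Lemma \ref{lem:start} extends it to a half ball. When two of these sets meet, their intersection is convex and meets $D_{c_*}$, so the two extensions agree on it. By compactness $\Psi$ extends to $D_c$ for some $c<c_*$. By \eqref{improved} and continuity we can keep $|d\Psi-I|\le1/10$. This contradicts the choice of $c_*$. So $c_*=0$, and undoing the scaling gives the lemma.
\end{proof}

\section{The loss of regularity in every wave gauge}

Here we prove Lemma \ref{lem:loss}. Suppose that $\Psi$ exists. Constants may now depend on $g$, $F$, $\Psi$, $r$ and $\delta$. Put
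\[
Y=\Psi^0+\Psi^1,\qquad w=(F^0+F^1)(\Psi,g\circ\Psi),\qquad G=(\pa g)\circ\Psi .
\]
Then $\pa Y$ and $w$ are in $C^\alpha$, and $\pa_vY\ge1/2$. Since $\Psi$ is bi-Lipschitz and $0<\sigma-1\le1$, \eqref{timereg} gives $G\in H^{\sigma-1}\cap L^q(rD)$. The gauge condition \eqref{gauge} says that $\Box_{\bg}Y=-w$, that is,
\begin{equation}\label{wave}
4\vartheta\,\pa_vY=4\pa_u\pa_vY+a^{-2}\pa_2^2Y+b^{-2}\pa_3^2Y+w .
\end{equation}

For small $h=2^{-n}$ the tube
\[
T_h=\{h\le u\le4h,\ \ r/2\le v\le r,\ \ |x'|^2\le rh\}
\]
lies in $rD$ and has volume $\sim h^2$. Take nonnegative smooth functions $\eta(v)$ and $\phi(x')$ of integral one, supported in $(r/2,r)$ and in $\{|x'|^2<r\}$, with $\phi$ radial. Let $\phi_h=h^{-1}\phi(\cdot/\sqrt h)$, and for $h\le u\le4h$ set
\[
\la Z\ra(u)=\int Z\,\eta\,\phi_h\,dv\,dx',\qquad J_v=\la\pa_vY\ra,\qquad J_A^h=\la\pa_A^2Y\ra .
\]
Averaging \eqref{wave} gives
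\begin{equation}\label{avg}
4\vartheta J_v=4J_v'+a^{-2}J_2^h+b^{-2}J_3^h+\la w\ra .
\end{equation}
All terms are continuous in $u$, as we see by integrating by parts in $v$ and $x'$. We will take a third difference of \eqref{avg} and show that the right side cannot balance the left.

\smallskip
\emph{Step 1: the transverse second derivatives.} We claim that
\begin{equation}\label{JA}
|J_A^h(u)-J_A^h(h)|\ls h^{\alpha/2},\qquad |J_A^h(u)|\ls1 .
\end{equation}
We have $(J_A^h)'=\int\pa_uY\,\eta\,\pa_A^2\phi_h$. The kernel $\pa_A^2\phi_h$ has mean zero and $L^1$ norm $O(h^{-1})$, and $\pa_uY$ varies by $O(h^{\alpha/2})$ across its support. This gives the first bound.

For the second we compare consecutive scales. A radial function of mean zero is the Laplacian of a radial function supported in the same disc. Hence $\phi_h-\phi_{h/2}=\Delta_{x'}[\phi^*(x'/\sqrt h)]$ for a fixed $\phi^*\in C_0^\infty(\{|x'|^2<r\})$, and at $u=h$
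\[
J_A^h-J_A^{h/2}=\int\Delta_{x'}Y\;\eta\;\pa_A^2[\phi^*(x'/\sqrt h)]\,dv\,dx' .
\]
The last factor has mean zero and $L^1$ norm $O(1)$. By \eqref{wave},
\[
\Delta_{x'}Y=4\vartheta\pa_vY-4\pa_v\pa_uY-w+(1-a^{-2})\pa_2^2Y+(1-b^{-2})\pa_3^2Y .
\]
The first three terms contribute $O(h^{\alpha/2})$, after we move $\pa_v$ onto $\eta$ in the second. In the last two we move one derivative onto the kernel. This costs $h^{-1/2}$, which is compensated by $|1-a^{-2}|+|1-b^{-2}|\ls h^{1/2}$, so they also contribute $O(h^{\alpha/2})$. Together with the first bound this gives $|J_A^h(h)-J_A^{h/2}(h/2)|\ls h^{\alpha/2}$. Summing over dyadic $h$ proves \eqref{JA}.

\smallskip
\emph{Step 2: the oscillation in $u$.} Let $\osc_hZ$ be the mean of
\[
|Z(u,v,x')-Z(u',v,x')|
\]
over $(u,v,x')\in T_h$ and $u'\in[h,4h]$. We claim that
\begin{equation}\label{osc}
\osc_h\pa_u^2Y+\osc_h\pa_uw\ls h^{\sigma-2}\ep_h,
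\end{equation}
where $\ep_h$ is bounded, and $\sum_h\ep_h^2<\infty$ if $\sigma=2$.

For the metric \eqref{rosen}, $\bar\Gamma^\beta_{uu}=0$. So \eqref{hess} gives $\pa_u^2\Psi=-\Gamma(\Psi)(\pa_u\Psi,\pa_u\Psi)$. It follows that both $\pa_u^2Y$ and $\pa_uw$ have the form $Z=b_1G+b_0$, where $b_0,b_1$ are Lipschitz functions of $(\Psi,g\circ\Psi,\pa_u\Psi)$. In particular $|\pa_ub_i|\ls1+|G|$, and on almost every $u$-line
\[
|Z(u)-Z(u')|\ls|G(u)-G(u')|+(1+|G(u')|)\int_h^{4h}(1+|G|)\,du .
\]
By H\"older's inequality the mean of the last term is
\[
O(h^{1-4/q})=O(h^{\sigma-2}h^{(\sigma-1)/3}).
\]
For the first term, extend $G$ to $H^{\sigma-1}(\R^4)$. A translation by $O(h)$ changes it by $O(h^{\sigma-1})$ in $L^2$. As $|T_h|\sim h^2$, we get $\osc_hG\ls h^{\sigma-2}$. If $\sigma=2$ we have more precisely $\osc_hG\ls\|\pa_uG\|_{L^2(T_h)}$, and the tubes have bounded overlap. This proves \eqref{osc}.

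\smallskip
\emph{Step 3: the contradiction.} Let
\[
\Delta^3Z=Z(4h)-3Z(3h)+3Z(2h)-Z(h).
\]
This functional annihilates quadratic polynomials. So it is the integral of $Z'$ against a kernel of mean zero and size $O(1)$, and also the integral of $Z''$ against a kernel of mean zero and size $O(h)$. Since
\[
J_v''=-\int\pa_u^2Y\,\eta'\phi_h,\qquad (J_A^h)''=\int\pa_u^2Y\,\eta\,\pa_A^2\phi_h,
\]
the estimate \eqref{osc} implies
\[
|\Delta^3J_v'|+|\Delta^3J_A^h|+|\Delta^3\la w\ra|\ls h^{\sigma-1}\ep_h .
\]
Evaluate $\Lambda$ and $\lambda$ at $h$. By \eqref{asym} and \eqref{JA},
\[
|\Delta^3((a^{-2}-1)J_2^h)|+|\Delta^3((b^{-2}-1)J_3^h)|\ls h\lambda\Lambda+h^{1+\alpha/2}\Lambda=o(h\lambda\Lambda^2).
\]
On the other hand $J_v\ge1/2$, and $J_v$ varies by $O(h^\alpha)$ on $[h,4h]$. So \eqref{asym} gives
\[
\Delta^3(\vartheta J_v)=J_v(h)\,\Delta^3\vartheta+O(h^{1+\alpha}\Lambda^2)\gtrsim h\lambda\Lambda^2 .
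\]
Applying $\Delta^3$ to \eqref{avg}, we conclude that for small $h$
\[
\lambda\Lambda^2\ls h^{\sigma-2}\ep_h .
\]
If $s<2$ this says that $h^{2s-4}|\log h|^{-4}\ls h^{\sigma-2}$, which is false because $\sigma>2s-2$. If $s=\sigma=2$ it says that $\ep_{2^{-n}}\gtrsim n^{-1/3}$, which is not square summable. This proves Lemma \ref{lem:loss}.\qed

\section{Solving the constraint equations}

It remains to prove Lemma \ref{lem:dense}. We use the variables $U=(\mathfrak h,\pi)$, where
\[
\mathfrak h^{ij}=(\det\gamma)\gamma^{ij}-\delta^{ij},\qquad \pi^{ij}=k^{ij}-(\operatorname{tr}k)\gamma^{ij}.
\]
The map $(\gamma-e,k)\mapsto U$ is a pointwise change of variables, and a homeomorphism of the open subset of $\mathcal X$ on which the metric is positive. The second order terms of $(\det\gamma)R(\gamma)$ are exactly those of $-\pa_i\pa_j\mathfrak h^{ij}$. Hence \eqref{constraints} becomes the semilinear system
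\[
PU=N(U),\qquad PU=(\pa_i\pa_j\mathfrak h^{ij},\ \pa_i\pi^{ij}),
\]
where $N$ is quadratic in $(\pa\mathfrak h,\pi)$ with coefficients smooth in $\mathfrak h$. Let $p=6/(7-2s)\le 2$ and
\[
\mathcal L=L^{6/5}\cap L^p\ \subset\ \mathcal Y=\dot H^{-1}\cap\dot H^{s-2}.
\]
For $U\in\mathcal X$ we have $\mathfrak h\in L^\infty$ and $(\pa\mathfrak h,\pi)\in L^2\cap L^{6/(5-2s)}\subset L^3$. By H\"older's inequality $N$ is a $C^1$ map into $\mathcal L$, and $P:\mathcal X\to\mathcal Y$ is bounded.

\begin{lemma}\label{lem:glue}
Let $U_0\in\mathcal X$ solve the constraints, and let $x_0\in\R^3$. To each $U_1\in\mathcal X$ near $U_0$ one can assign a solution $U\in\mathcal X$ of the constraints, with $U\to U_0$ as $U_1\to U_0$, which has the following property. If $U_1$ solves the constraints in a ball centered at $x_0$, then $U=U_1$ in that ball.
\end{lemma}

\begin{proof}
Take $x_0=0$. We first recall the kernels of \cite{MT}, in a slightly different form. Let $C$ be a closed convex cone in which any two vectors have nonnegative inner product. Let $\eta$ be homogeneous of degree zero, smooth away from the origin, supported in $C$ and of integral one over the unit sphere. Put
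\[
W^i=\frac{\eta\,x^i}{|x|^3},\qquad K^{ij}=x^iW^j,\qquad L^{ij}_l=W^i\delta^j_l+W^j\delta^i_l-\pa_lK^{ij}.
\]
Then $\pa_iW^i=\delta_0$ and $\pa_jK^{ij}=W^i$. Hence $\pa_i\pa_jK^{ij}=\delta_0$ and $\pa_iL_l^{ij}=\delta^j_l\delta_0$. The kernels are symmetric in $i,j$, smooth away from the origin, and homogeneous of degrees $-1$ and $-2$. Their Fourier transforms are thus $O(|\xi|^{-2})$ and $O(|\xi|^{-1})$. So $S_Cf=(K*f^0,L_l*f^l)$ is a bounded right inverse $\mathcal Y\to\mathcal X$ of $P$.

Take a finite partition of unity $\eta_j$, homogeneous of degree zero and subordinate to such cones $C_j$. By Hardy's inequality, interpolation and duality, multiplication by $\eta_j$ is bounded on $\mathcal Y$. Hence $Sf=\sum S_{C_j}(\eta_jf)$ is again a bounded right inverse of $P$. Since $|x+z|\ge|x|$ for $x,z\in C_j$, for every $R$
\begin{equation}\label{causal}
f=0\ \text{ in }B_R\quad\Longrightarrow\quad Sf=0\ \text{ in }B_R .
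\end{equation}

Let $\mathcal K=N'(U_0)S$. We have $N'(U_0)(\mathfrak h,\pi)=b_1(\pa\mathfrak h,\pi)+b_0\mathfrak h$ with $b_1\in L^3$ and $b_0\in\mathcal L$. For any measurable set $\mathcal O$,
\begin{equation}\label{K}
\|\mathcal Kf\|_{\mathcal L(\mathcal O)}\ls\big(\|b_1\|_{L^3(\mathcal O)}+\|b_0\|_{\mathcal L(\mathcal O)}\big)\|f\|_{\mathcal Y}.
\end{equation}
Approximating $b_0,b_1$ by test functions and using Rellich's theorem, we see that $\mathcal K$ is compact on $\mathcal Y$.

We claim that $I-\mathcal K$ is injective. If $f=\mathcal Kf$, then $f\in\mathcal L$. Suppose that $f\neq0$, and let $R\ge0$ be maximal such that $f=0$ in $B_R$. For $\mathcal O=B_{R'}\setminus B_R$, \eqref{causal} gives $1_{\mathcal O}f=1_{\mathcal O}\mathcal K(1_{\mathcal O}f)$. If $R'>R$ is close to $R$, then \eqref{K} forces $1_{\mathcal O}f=0$, a contradiction. By the Fredholm alternative $I-\mathcal K$ is invertible on $\mathcal Y$. For the same reason it is invertible on each of the closed invariant subspaces $\mathcal Y_R=\{f: f=0\text{ in }B_R\}$.

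For $U_1$ near $U_0$, the map
\[
f\mapsto f-(I-\mathcal K)^{-1}\big(f+PU_1-N(U_1+Sf)\big)
\]
is a contraction of a small ball in $\mathcal Y$. Its fixed point tends to zero as $U_1\to U_0$, and $U=U_1+Sf$ solves the constraints. If $U_1$ solves them in $B_R$, the map preserves $\mathcal Y_R$. Then $f\in\mathcal Y_R$, and $U=U_1$ in $B_R$ by \eqref{causal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
Let $x_0$ be the center of $\Omega$. By Lemma \ref{lem:glue} it suffices to approximate given data in $\mathcal X$ by pairs $(\gamma,k)$ of the following kind: on some ball $B_R(x_0)\Subset\Omega$ they equal \eqref{pwdata}, in affine coordinates in which the ball is contained in $\{0<x_1<1/2\}$ and has the origin on its boundary. Such a ball contains $r_0E$ for small $r_0$. The pairs need not satisfy the constraints outside it.

First approximate by a smooth pair. Then use a cutoff at scale $R$ to replace $(\gamma,k)$ by $(\gamma(x_0),0)$ on $B_R(x_0)$. This changes the pair by $O(R^{5/2-s})$ in $\mathcal X$. Fix a small $R$, and choose affine coordinates as above in which $\gamma(x_0)$ is Euclidean. In them the ball is an ellipsoid $E'$, whose cross sections $x_1=\mathrm{const}$ have area $O(x_1)$. We claim that
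\begin{equation}\label{norm}
\|\bar\gamma-e\|_{H^s(E')}\ls\delta .
\end{equation}
If $s=2$, then $|\pa^2\bar\gamma|\ls\delta x_1^{-1}|\log x_1|^{-2/3}$, and \eqref{norm} follows from
\[
\int_0^{1/2}x_1^{-1}|\log x_1|^{-4/3}dx_1<\infty .
\]
If $s<2$, then $|\pa^j(\bar\gamma-e)|\ls\delta x_1^{s-1-j}|\log x_1|^{-2}$ for $j\le2$. Decompose $\bar\gamma-e$ smoothly into pieces supported where $x_1\sim2^{-n}$. The $n$th piece has $H^j(E')$ norm $O(\delta\,2^{n(j-s)}n^{-2})$ for $j=1,2$. By interpolation its $H^s$ norm is $O(\delta n^{-2})$, which is summable.

Extend $\bar\gamma-e$ from $E'$ to a tensor $\gamma_\delta$ with $\|\gamma_\delta\|_{H^s(\R^3)}\ls\delta$, and add $(\gamma_\delta,-\frac12\pa_1\gamma_\delta)$ to our pair. The result equals \eqref{pwdata} on $E'$, and it converges to the pair as $\delta\to0$. This completes the proof of the lemma, and of Theorem \ref{main}.
\end{proof}

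\begin{thebibliography}{MOT}
\bibitem[CG]{CG} N. Camps and L. Gassot, \emph{Pathological set of initial data for scaling-supercritical nonlinear Schr\"odinger equations}, arXiv:2203.04840.
\bibitem[CB]{CB} Y. Four\`es-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. 88 (1952), 141--225.
\bibitem[EL]{EL} B. Ettinger and H. Lindblad, \emph{A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates}, Ann. of Math. 185 (2017), 311--330.
\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem[G]{G} J. Gl\"ockle, \emph{Initial data rigidity implies spacetime rigidity}, arXiv:2504.16095.
\bibitem[HZ]{HZ} S. Hirsch and Y. Zhang, \emph{Initial data sets with vanishing mass are contained in pp-wave spacetimes}, arXiv:2403.15984.
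\bibitem[KR]{KR} S. Klainerman and I. Rodnianski, \emph{Rough solutions of the Einstein-vacuum equations}, Ann. of Math. 161 (2005), 1143--1193.
\bibitem[KRS]{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$ curvature conjecture}, Invent. Math. 202 (2015), 91--216.
\bibitem[LL]{LL} D. Lee and P. LeFloch, \emph{The positive mass theorem for manifolds with distributional curvature}, Comm. Math. Phys. 339 (2015), 99--120.
\bibitem[L1]{L1} H. Lindblad, \emph{Counterexamples to local existence for semi-linear wave equations}, Amer. J. Math. 118 (1996), 1--16.
\bibitem[L2]{L2} H. Lindblad, \emph{Counterexamples to local existence for quasilinear wave equations}, Math. Res. Lett. 5 (1998), 605--622.
\bibitem[LM]{LM} J. Luk and G. Moschidis, \emph{On the non-existence of trapped surfaces under low-regularity bounds}, arXiv:2204.09855.
\bibitem[MOT]{MOT} Y. Mao, S.-J. Oh and Z. Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.
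\bibitem[MT]{MT} Y. Mao and Z. Tao, \emph{Localized initial data for Einstein equations}, arXiv:2210.09437.
\bibitem[PT]{PT} T. Parker and C. Taubes, \emph{On Witten's proof of the positive energy theorem}, Comm. Math. Phys. 84 (1982), 223--238.
\bibitem[ST]{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005), 291--366.
\bibitem[SuT]{SuT} C. Sun and N. Tzvetkov, \emph{Concerning the pathological set in the context of probabilistic well-posedness}, arXiv:2001.10293.
\bibitem[W]{W} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981), 381--402.
\end{thebibliography}

\end{document}
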